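\documentclass[10pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\err}{\mathcal{E}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Painlev\'e's Problem in Hyperbolic Space and, for Almost All Masses, on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how many gravitating bodies are needed for a non-collision singularity in a space of constant non-zero curvature. In hyperbolic space such singularities occur, for suitable masses, if and only if there are at least four bodies. In our examples three of the bodies reach the ideal boundary in finite time.

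On the sphere three bodies are enough, and the masses need be neither small nor symmetric. For all masses outside a closed set of measure zero, and for every energy, there is a collision-free solution whose positions have no limit at some finite time. Both results are obtained by gluing together infinitely many scattering orbits of flat 3-body problems. On the sphere these orbits are found without a small parameter, using the spiralling of solutions near a collinear triple collision.
\end{abstract}

\section*{Background and outline}

Newton's law of gravitation has a natural counterpart on the sphere and in hyperbolic space. Much is known about two bodies. The reduction and relative equilibria are treated in \cite{BGMM} and by Arathoon \cite{Ar}, non-integrability and chaos in \cite{Sh,Bo}, and collisions in \cite{AB}. As Arathoon notes, his reduction is special to two bodies. For more bodies, even the question of how a solution can cease to exist has remained open.

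In flat space Painlev\'e \cite{Pa} proved that every singularity of the 3-body problem is a collision, and conjectured that this fails for more bodies. Mather and McGehee \cite{MM} found collinear solutions which become unbounded in finite time after infinitely many regularised collisions. Collision-free examples were given by Xia \cite{Xia} for five bodies, by Gerver \cite{Ge} for many bodies in the plane, and by Xue \cite{Xue} and Gerver, Huang and Xue \cite{GHX} for four. All of these restrict the masses.

The curved version of the question was raised by Diacu, P\'erez-Chavela and Santoprete \cite{DPS} and by Diacu \cite{Di}. Diacu suggested that non-collision singularities might exist in negative curvature, and that compactness seems to exclude them on the sphere. We prove that in hyperbolic space they exist, for suitable masses, precisely when \(N\ge4\) (Theorem~\ref{hyp}). On the sphere they exist for \(N=3\), for almost every choice of masses and at every energy (Theorem~\ref{sph}).

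In both cases the energy is supplied by a shrinking binary. In hyperbolic space a light messenger shuttles between the binary and a fourth body. This is the arrangement of \cite{MM,Xue}, and as in those papers the rapidly turning phase of the binary is used for steering. On the sphere no fourth body is needed. Two bodies with zero total momentum move on a common great circle: these are the cocircular motions in Arathoon's most singular reduced space. A binary and a single body with zero total momentum therefore meet again and again. The difficulty is to make the binary shrink, without collisions, when there is no small mass to expand in. For this we use McGehee's collision manifold \cite{Mc}, and the spiralling near Euler's configuration which Moeckel \cite{Mo} used to produce chaos. The idea of joining geodesic arcs by close encounters is familiar from orbits of the second species \cite{BM,Bo}.

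We begin by showing that fewer bodies will not do, and by introducing the flat problems which describe a close encounter. Section 2 contains the two gluing tools, which require no estimates on derivatives of the curved flow. Sections 3 and 4 treat hyperbolic space and the sphere, and are independent of each other.

\section{Introduction}

\subsection{The problem setting}

Realise \(S^n\) and \(H^n\), for \(n\ge2\), by \(\langle q,q\rangle=\kappa\) in Euclidean space (\(\kappa=1\)) or Minkowski space (\(\kappa=-1\), upper sheet). Write \(\sn,\cs\) for \(\sin,\cos\) or \(\sinh,\cosh\) accordingly. Two bodies at distance \(d_{ij}\) have potential energy \(-m_im_j\cs d_{ij}/\sn d_{ij}\), and the equations of motion are
\begin{equation}\label{eom}
\ddot q_i=-\kappa|\dot q_i|^2q_i+\sum_{j\ne i}m_j\frac{q_j-q_i\cs d_{ij}}{\sn^3d_{ij}}.
\end{equation}
The energy \(H\) and the momentum \(J=\sum m_iq_i\wedge\dot q_i\) are conserved. The momentum of a subset of the bodies is changed only by forces from the others. A solution with maximal interval \([0,T)\), \(T<\infty\), has a \emph{non-collision singularity} if the positions do not all converge in the space as \(t\to T\). Totally geodesic surfaces are invariant, so our constructions are made with \(n=2\).

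The \emph{centre} \(Q\) of two nearby bodies is the normalisation of \(m_1q_1+m_2q_2\). Suppose that they are a small distance \(d\) apart, have speeds at most \(w\), and receive accelerations at most \(F\) from the other bodies. Then the covariant acceleration of \(Q\) satisfies
\begin{equation}\label{centre}
|\nabla_t\dot Q|\le C(1+dw^2+F).
\end{equation}
Indeed, apart from the outside forces, \(m_1\ddot q_1+m_2\ddot q_2\) is a combination of \(q_1\) and \(q_2\) with coefficients \(O(w^2+1/d)\). The parts of \(q_1,q_2\) orthogonal to \(Q\) are \(O(d)\), and the normalising factor has derivative \(O(dw)\).

\subsection{Too few bodies}

The following is Painlev\'e's argument, with \eqref{centre} in place of the centre of mass integral.

\begin{propn}\label{few}
There are no non-collision singularities for two bodies in either geometry, nor for three bodies in \(H^n\).
\end{propn}
\begin{proof}
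For two bodies the energy keeps \(d=d_{12}\) away from \(\pi\) on the sphere, and gives \(w^2\le C(1+1/d)\). Hence \(d\) has a limit as \(t\to T\), which must be zero. By \eqref{centre}, \(Q\) converges.

For three bodies in \(H^n\), the least distance \(d\) tends to zero at a singularity \cite[Theorem 1]{Di}, and again \(dw^2\) is bounded. While the diameter of the configuration is at least \(\eta\), and \(t\) is close to \(T\), the closest pair does not change. Its centre and the third body then have bounded covariant accelerations. The distance function of \(H^n\) is convex, so the distance between them has second derivative at least \(-C(\eta)\). The diameter therefore cannot go from \(\eta\) to \(2\eta\) and back in arbitrarily short times. Either it stays away from zero, in which case all positions converge, or it tends to zero.

In the second case let \(S=\sum m_iq_i\), \(M=\sum m_i\) and \(2I=-\langle S,S\rangle-M^2\ge0\). The kinetic energy \(K\) tends to infinity. At the normalisation of \(S\), the rotational part of \(J\) is \(o(\sqrt K)\). So is the translational part, since the difference of their squares is a conserved Casimir. Thus \(\langle\dot S,\dot S\rangle\le o(K)\), while \eqref{eom} and the energy relation give \(-\langle S,\ddot S\rangle=MK+o(K)\). Hence \(\ddot I\ge MK/2\) near \(T\). As \(I\to0\) we have \(\dot I\le0\), so \(K\) is integrable and the positions converge.
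\end{proof}

\subsection{Two flat problems}

For \(\sigma=\pm1\) let \(F_\sigma\) be the 3-body problem in \(\C\) with potential
\[
-\frac{m_1m_2}{r_{12}}-\sigma m_3\Big(\frac{m_1}{r_{13}}+\frac{m_2}{r_{23}}\Big).
\]
The problem \(F_+\) describes three nearby bodies. On the sphere, replacing \(q_3\) by \(-q_3\) reverses the sign of its interactions and preserves its momentum. Thus \(F_-\) describes a binary near the antipode of the third body. Binary collisions in these flat problems are always regularised.

Put \(m=m_1+m_2\), \(x=q_1-q_2\) and \(y=q_3-(m_1q_1+m_2q_2)/m\), with reduced masses \(\mu=m_1m_2/m\) and \(\nu=mm_3/(m+m_3)\). When \(x\) is bounded and \(y\) is large,
\[
\ddot x=-mx/|x|^3+f,\qquad f=O(|y|^{-3}),\qquad \ddot y=O(|y|^{-2}).
\]
Let \(a\) be the osculating semi-major axis of \(x\). The \emph{shape} of the binary is \(s=(e,g)\in S^2\), where \(e\in\C\) is the eccentricity vector and \(g=x\wedge\dot x/\sqrt{ma}\). Introduce Levi-Civita's variables \(x=u^2\), \(w=\sqrt{a/m}\,\bar u\dot x\) and \(dt=2\sqrt{a/m}\,|u|^2d\theta\). Then
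\begin{equation}\label{LC}
u_\theta=w,\qquad w_\theta=-u+\frac{2a}{m}\big(|u|^2\bar uf+\langle uw,f\rangle w\big),
\end{equation}
with \(2a=|u|^2+|w|^2\), \(2ae=-u^2-w^2\) and \(ag=\im(\bar uw)\). We write \(z=(u\cos\theta-w\sin\theta,\,u\sin\theta+w\cos\theta)\). Then \(z_\theta=O(|f|)\), and \(a,s\) are functions of \(z\).

A solution \emph{escapes} forwards if \(a\to a^+\in(0,\infty)\) and \(\dot y\to v^+\ne0\) as \(t\to\infty\). In \(F_+\) any pair may play the role of the binary. Limits in backward time carry a minus sign.

\begin{lem}\label{limits}
Escape is an open condition on the initial data and the masses. The limits \(a^+,s^+,v^+\) exist and are analytic. As \(\theta\to\infty\), the quantities \(a,s,\dot y,y/\theta\) converge locally uniformly together with their derivatives in the data, and the first three converge at the rate \(O(1/\theta)\).
\end{lem}
\begin{proof}
Keep \(\theta\) real and complexify the data. While \((z,\dot y)\) stays in a small complex ball, the equation \(y_\theta=2\sqrt{a/m}\,|u|^2\dot y\) keeps \(y/\theta\) near a non-zero real vector for large \(\theta\). There the equations are holomorphic and \((z,\dot y)_\theta=O(\theta^{-2})\). If we start from a large enough \(\theta\), the ball is never left and the convergence is uniform on a complex neighbourhood.
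\end{proof}

An \emph{encounter} is a solution which escapes in both directions. It is \emph{clean} if it has no collisions and \(g^\pm\ne0\).

\subsection{A light third body}

We shall need one explicit family of encounters. Let \(m_1=m_2=\frac12\) and \(m_3=\delta^2\). Let \(\tilde x\) be the position of the centre of mass of bodies 1 and 3 relative to body 2, and write
\[
\rho=q_3-q_1=y-x/2=\delta^2R(t/\delta^3).
\]
At \(t=0\) we prescribe \((\tilde x,\dot{\tilde x})\) near a Kepler state of negative energy with \(\tilde x\notin(-\infty,0]\). We prescribe the regularised state of \(R\) near the closest approach of a positive energy solution of
\[
R''=-\sigma R/(2|R|^3)
\]
lying in \([0,\infty)\). Let \(W^\pm\) be the limiting velocities of this Kepler problem for the prescribed data.

\begin{lem}\label{light}
For small \(\delta\) these data give an encounter whose binary is \(1,2\) at both ends. For \(I=a\) or \(I=s\),
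\[
\delta v^\pm=W^\pm+o(1),\qquad I^\pm=I(\tilde x,\dot{\tilde x})-2\delta\,\frac{\partial I}{\partial\dot x}\cdot W^\pm+o(\delta).
\]
These expansions may be differentiated with respect to the data.
\end{lem}
\begin{proof}
Fix a large \(L\). For \(|t|\le L\delta^3\) the regularised equation for \(R\) is an analytic \(o(1)\) perturbation of the Kepler problem, and \((\tilde x,\dot{\tilde x})\) changes by \(O(\delta^3)\). At the ends of this interval \(x=\tilde x+o(\delta)\), \(\dot x=\dot{\tilde x}-2\delta R'+o(\delta)\) and \(\delta\dot y=R'+o(1)\).

From there use \eqref{LC}, starting at \(\theta=0\). While \(z\) and \(\delta\dot y\) stay in small complex balls,
\[
|\rho|\asymp L\delta^2+|\theta|/\delta,\qquad |\rho+x|\asymp1+|\theta|/\delta .
\]
Since \(f=O(\delta^2|\rho|^{-2})\) and \(\ddot y=O(|\rho|^{-2})\), the remaining changes in \(z/\delta\) and \(\delta\dot y\) are \(O(1/L)\). So the balls are never left, and \(\delta v^\pm\) and \((I^\pm-I)/\delta\) are uniformly bounded on a fixed complex neighbourhood. For real data we identify their limits by letting \(\delta\to0\) and then \(L\to\infty\). Vitali's theorem finishes the proof.
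\end{proof}

\section{Gluing}

\subsection{Leaving an encounter}

Take the stereographic chart centred at a point \(Z\), scaled to be isometric there. We \emph{insert} a flat state at scale \(\varepsilon\) by placing its centre of mass at the origin, multiplying positions by \(\varepsilon\), and multiplying momenta by \(\varepsilon^{-1/2}\). For \(F_-\) the third body is then moved to its antipode. In \emph{local units} length is measured in \(\varepsilon\) and time in \(\varepsilon^{3/2}\).

Given an orthonormal frame at the centre \(Q\) of a binary, let \(\hat x\) and \(\hat v\) be the components of \(q_1-q_2\) and \(\dot q_1-\dot q_2\) in this frame. They define the elements \(a,s\) and the \emph{polar angle} \(\arg\hat x\), which we follow continuously. When \(g\ne0\), the elements and the polar angle determine \((\hat x,\hat v)\).

\begin{lem}\label{leave}
The following hold in local units, and also in backward time.
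\begin{enumerate}
\item[(a)] Insert a state near a given point of a clean encounter, with bounded total momentum, and allow outside forces \(O(\varepsilon)\). At time \(t=\varepsilon^{-1/2}\) the inserted positions are within \(O(t)\) of \(Z\), and \(|y|\asymp t\). The elements, and the velocities of \(Q\) and of the single body, are within \(O(\varepsilon^{1/2})\) of their limits along the flat solution with the same data.
\item[(b)] Suppose that a binary has bounded speeds, with \(a\asymp1\) and \(|g|\asymp1\). Suppose that the other bodies, and on the sphere their antipodes, are at distance at least \(r\gg1\). Then \(\nabla_t\dot Q=O(\varepsilon^2+r^{-2})\). In a parallel frame the elements change at the rate \(O(\varepsilon^2+r^{-3})\). Up to a bounded term, the polar angle advances at the rate \(\operatorname{sign}(g)\sqrt{m/a^3}+O(\varepsilon^2+r^{-3})\).
\end{enumerate}
\end{lem}
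\begin{proof}
(a) Within distance \(O(\varepsilon^{-1/2})\) of \(Z\) the equations differ from the flat ones by \(O(\varepsilon)\). After a fixed initial time, compare the curved and flat solutions at equal \(\theta\). Let \(\Delta(\theta)\) be \(\varepsilon\) plus the largest difference so far in \((z,\dot y)\). The difference in \(y\) is \(O(\theta\Delta)\), so
\[
\Delta(\theta)\le C\varepsilon\theta+C\int^\theta\vartheta^{-2}\Delta(\vartheta)\,d\vartheta .
\]
Gronwall's inequality gives \(\Delta=O(\varepsilon\theta)\). Now use \(\theta\asymp t\) and Lemma~\ref{limits}.

(b) The first claim is \eqref{centre}. The derivative of a parallel frame is normal to the surface and is \(O(\varepsilon)\). The normal components of \(q_1-q_2\) and of its derivative are also \(O(\varepsilon)\). The first term on the right of \eqref{eom} has size \(O(\varepsilon)\) and makes an angle \(O(\varepsilon)\) with the normal at \(Q\). Hence
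\[
\dot{\hat x}=\hat v+O(\varepsilon^2),\qquad \dot{\hat v}=-m\hat x/|\hat x|^3+O(\varepsilon^2+r^{-3}).
\]
The claims follow, because the polar angle differs from the mean longitude by a bounded amount.
\end{proof}

In a conformal chart the potential of two nearby bodies is an analytic function divided by their Euclidean distance, and each kinetic term is an analytic multiple of \(|p_i|^2\). Levi-Civita's transformation therefore regularises their collision analytically. With this understood, part (a) holds by the same proof for two bodies near a positive energy Kepler collision orbit.

\subsection{Solving the matching equations}

Our unknowns will be sequences \(\mathbf x_k,\mathbf y_k\), \(k\ge0\), of vectors in fixed small balls about the origin. An \emph{error term} \(\err\) in the \(k\)th equation is a continuous function of finitely many unknowns which is bounded by \(\eta\vartheta^k\). Here \(\vartheta<1\) is fixed, and \(\eta\) can be made as small as we please.

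\begin{lem}\label{shadow}
Let \(\Phi_k\) be a periodic sequence of smooth maps with \(\Phi_k(0)=0\). For small \(\eta\), the system
\begin{equation}\label{normal}
\mathbf x_{k+1}=\Phi_k(\mathbf x_k)+\err,\qquad \mathbf y_k=\err
\end{equation}
has a solution with \(|\mathbf x_k|+|\mathbf y_k|\le C\eta r^k\) for some \(r<1\).
\end{lem}
\begin{proof}
Let \(p\) be the period and \(A_k=D\Phi_k(0)\). Choose \(r\in(\vartheta,1)\) so that \(r^p\) is not the modulus of an eigenvalue of \(A_{p-1}\cdots A_0\). The recurrence \(\mathbf x_{k+1}=A_k\mathbf x_k+\mathbf b_k\) is solved by summing forwards from \(0\) on the spectral subspace of modulus less than \(r^p\), and backwards from infinity on its complement. This solution operator \(G\) is bounded for the norm \(\sup r^{-k}|\mathbf x_k|\), and on bounded sets it is continuous for the product topology. For a large \(C\) and small \(\eta\), the map
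\[
(\mathbf x,\mathbf y)\longmapsto\big(G[\Phi(\mathbf x)-A\mathbf x+\err],\ \err\big)
\]
sends the compact convex set \(|\mathbf x_k|,|\mathbf y_k|\le C\eta r^k\) continuously into itself. It has a fixed point by the Schauder--Tychonoff theorem.
\end{proof}

Two operations will bring our equations into the form \eqref{normal}. An equation \(\Psi(\mathbf y)=\err\), with \(\Psi\) a local diffeomorphism fixing the origin, is equivalent to one of the form \(\mathbf y=\err\). Once we have such an equation, we may substitute it for \(\mathbf y\) in the others.

\section{Hyperbolic space}

\subsection{A model on the line}

Let three \emph{particles} move uniformly on a line. From left to right they are the binary \(1,2\), which carries its elements \(a,s\), the messenger \(3\), and body \(4\). When the messenger meets body 4 they \emph{bounce} elastically. When it meets the binary, momentum is conserved, and the elements and the relative velocity change according to an encounter of \(F_+\) with real \(v^-<0<v^+\). A \emph{round} lasts from one encounter to the next. Let \(\Theta\) be its duration multiplied by \((a^+)^{-3/2}\).

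\begin{propn}\label{model}
For \((m_1,\dots,m_4)\) in a non-empty open set, the model has a motion with the following properties.
\begin{enumerate}
\item[(i)] After two rounds it repeats, with \(a\) multiplied by \(\Lambda\), velocities by \(\Lambda^{-1/2}\) and positions by \(\Omega\), where \(1<\Omega<\Lambda^{-1/2}\).
\item[(ii)] The outer particles move away from the origin at non-zero speeds less than \(1/100\) of the messenger's. Their distances from the origin agree to within one per cent.
\item[(iii)] The encounters are clean. Near each of them, encounters modulo time translation have coordinates \(a^-,s^-,\re v^-,\im v^-,\im v^+\) and one further parameter \(\phi\).
\item[(iv)] In these coordinates \(\partial\Theta/\partial\phi\ne0\).
\end{enumerate}
\end{propn}
\begin{proof}
Take masses \((\frac12,\frac12,\delta^2,1)\) and use Lemma~\ref{light}, with \(R\) at closest approach and \(\phi=\arg\tilde x\). A Kepler orbit near a collision orbit has \(|W^\pm|\) and the two directions of \(W^\pm\) as coordinates. This gives the coordinates in (iii). Put \(p=\delta|v^-|\). When \(v^\pm\) are real, the elements change to first order as if \(\dot x\) received the kick \(k=-4\delta p\). If the messenger strikes body 2 instead, the kick is \(k=4\delta p\). Since \(e=-i(x\wedge\dot x)\dot x-x/|x|\), at \(a=1\) we have
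\begin{equation}\label{kick}
\Delta\log a=2k\re\dot x+o(\delta),\qquad \Delta e=-ik\,(g-\dot x\im x)+o(\delta).
\end{equation}
Restrict to zero total momentum and zero total energy, the binding energy included. If \(V\) is the velocity of body 4, then to leading order the binary has velocity \(-V\) and \(p^2/2+V^2=1/(8a)\). Each round adds \(2\delta p+o(\delta)\) to \(V\).

Take \(a=1\), \(g=\frac14\) and \(e=|e|n\), where \(n=(1-i)/\sqrt2\). Strike body 1 at pericentre in the first round, and body 2 at apocentre in the second. At these points
\[
x=\pm(1\mp|e|)n,\qquad \dot x=\pm ign/(1\mp|e|).
\]
The quantity \(\dot x\im x\) is the same at both, so the leading changes in \(e\) cancel. Its time derivatives at the two points are positive multiples of \(n(1+i(1\pm|e|))\), and these are linearly independent. Over the two rounds,
\[
\Delta\log a=-8\sqrt2\,\delta p/g+o(\delta),\qquad \Delta\log(V\sqrt a)=4\delta p\,(1/V-\sqrt2/g)+o(\delta).
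\]
Regard \(\Delta e=0\) and \(\Delta\log(V\sqrt a)=0\), divided by \(\delta\), as equations for \(V\) and the two values of \(\phi\). In the limit they have a non-degenerate solution, with \(V=g/\sqrt2\) and \(p^2=3/16\). This persists for small \(\delta\).

The logarithm of the distance between the outer particles grows by \(4\delta V/p+o(\delta)\) in each round. Thus \(\Omega>1\), and
\[
\log(\Omega\Lambda^{1/2})=4\sqrt2\,\delta\,(g/p-p/g)+o(\delta)<0 .
\]
Placing the origin at the centre of the dilation gives (i) and (ii).

The duration of a round depends on \(\phi\) only through \(v^+\), and to leading order it is proportional to \(1/v^+\). The energy \(\nu|v^+|^2/2-1/(8a^+)\) does not depend on \(\phi\). Hence
\[
\partial_\phi\log\Theta=\Big(-\frac32+\frac1{8p^2}+o(1)\Big)\partial_\phi\log a^+ .
\]
This is non-zero by \eqref{kick}, because \(\re\ddot x\ne0\) at both points. This proves (iv).

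The only possible collision is between the messenger and the body it strikes, say body 1. Suppose that one occurs at \(t=0\), along a direction \(n'\), which is close to \(1\). For \(|t|\le\delta^{1/2}\) the non-central part of \(\ddot\rho\) is bounded, and \(|\rho|\ge c|t|/\delta\) increases with \(|t|\). So \(|\rho\wedge\dot\rho|\le C|\rho||t|\), the direction of \(\rho\) is \(n'+O(\delta|t|)\), and at \(t=\pm\delta^{1/2}\) the component of \(\dot\rho\) normal to \(n'\) is \(o(1)\). Outside this interval \(\dot y=\dot\rho+\dot x/2\) changes by \(o(1)\). Both \(v^+\) and \(v^-\) therefore have normal component \(\frac12\im\dot{\tilde x}+o(1)\ne0\), while their components along \(n'\) have opposite signs. They cannot both be real, so the encounter is clean.

Finally, for fixed \(\delta\), Lemma~\ref{limits} and the implicit function theorem allow us to vary the masses.
\end{proof}

\subsection{Realising the model}

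Identify the line with a geodesic of \(H^2\), the \emph{axis}. Use Fermi coordinates \((\alpha,\beta)\) about it, with metric \(\cosh^2\!\beta\,d\alpha^2+d\beta^2\). If a body has linear momentum \((P_1,P_2)\) in the orthonormal coordinate frame, then its contribution to \(J\) has components
\[
K^0=P_1\cosh\beta,\qquad K^\pm=e^{\pm\alpha}(P_2\mp P_1\sinh\beta).
\]
If \(N>4\), give the remaining bodies, the \emph{spectators}, arbitrary masses and a fixed reference state with distinct positions off the axis.

An \emph{event} of the model motion is an encounter, a bounce, or a passage of the messenger through the origin. A \emph{flight} joins consecutive events. Let \(\varepsilon_j\) be the value of \(a\), and \(D_j\) the distance covered by the messenger, in the \(j\)th flight. These two scales can be chosen independently in the model, and we take \(D_0=\varepsilon_0^{-1/4}\) with \(\varepsilon_0\) small. By Proposition~\ref{model}(i), any continuous quantity of size
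\begin{equation}\label{size}
O(D_j\varepsilon_j^{1/2}+1/D_j)
\end{equation}
is an error term.

\subsubsection*{The unknowns}

At each event we prescribe a state of all \(N\) bodies. The bodies taking part in an encounter or bounce are inserted at scale \(\varepsilon_j\) at a point \((\alpha,\beta)\). For this we choose their total momentum, and a point on a fixed local cross-section of the flat solution. For a bounce the flat solution is the Kepler collision orbit, and the section has coordinates \(\re v^-,\im v^\pm\). Every other particle is given a position \((\alpha,\beta)\) and a velocity, with \(\alpha=0\) for the messenger at a passage. A binary which is not in an encounter is also given elements and a real polar angle, counted from the last encounter. Finally, we choose the state of the spectators and the duration of each flight.

We measure \(\alpha\) in units of \(D_j\), \(a\) in \(\varepsilon_j\), particle velocities in \(\varepsilon_j^{-1/2}\), durations in \(D_j\varepsilon_j^{1/2}\), and the freely prescribed polar angles in \(D_j/\varepsilon_j\). In these units the model motion is periodic. The unknowns range over fixed small balls about its values.

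\subsubsection*{Half-flights}

Run the state at event \(j\) forwards, and the state at event \(j+1\) backwards, each for half of the duration. Collisions of bodies 3 and 4 are regularised for the moment. Let \(Z\) be the point from which a particle sets out. We claim that, after the initial stage covered by Lemma~\ref{leave}(a), its momentum \(J\), expressed in a frame at \(Z\), is constant up to a relative error term. It then follows a geodesic passing close to \(Z\) at each instant, and its distance from \(Z\) is its speed times the elapsed time, up to \(D_j\err\).

We prove the claim by continuity in time. The components of \(J\) at \(Z\) correspond to Killing fields of size \(O(e^l)\) at distance \(l\) from \(Z\). By Proposition~\ref{model}(ii), the messenger travels at most \(0.52D_j\) and the other particles at most \(0.01D_j\). Bodies which were far from a particle at the event stay at least \(0.45D_j\) away from it. They change its momentum at the rate \(O(e^{0.52D_j-0.9D_j})\). When the messenger has travelled a distance \(l\ge c\varepsilon_j^{1/2}\) from an encounter or bounce, its partner is at least \(0.9l\) away. The resulting change of momentum is at most
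\[
C\varepsilon_j^{1/2}\int_{c\varepsilon_j^{1/2}}^\infty\frac{e^l\,dl}{\sinh^2(0.9l)}=O(1).
\]
At a passage the spectators contribute \(O(\varepsilon_j^{1/2})\). As the momenta have size \(\varepsilon_j^{-1/2}\), the claim follows.

By Lemma~\ref{leave}(b), the elements of the binary, measured from the direction of \(\dot Q\), change by \(O(\varepsilon_j^{1/2}+\varepsilon_jD_j)\). Its polar angle advances at the Keplerian rate, up to a relative error term. The spectators have bounded accelerations, so their state changes by an error term.

\subsubsection*{The equations}

We now ask that the two half-flights end in the same state. For each particle we equate \(K^0\) and \(K^\pm\). For the binary we also equate the elements and the polar angle. In the last flight of a round we allow the polar angles to differ by the multiple of \(2\pi\) nearest to the model's advance in that round. We equate the states of the spectators.

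One more equation is needed for each particle. Let \(Z,Z'\) be its positions at the two events, with first coordinates \(\alpha,\alpha'\), and let \(q,q'\) be the ends of its two half-flights. We require
\begin{equation}\label{pos}
d(Z,q)+d(Z',q')=|\alpha'-\alpha|+\big[d(Z,q')+d(Z',q')-|\alpha'-\alpha|\big],
\end{equation}
where the square bracket is truncated to \([-1,1]\). In our units the bracket is an error term.

These equations do force the states to agree. If the momenta agree, they determine an oriented geodesic passing close to both \(Z\) and \(Z'\). The truncation is then inactive, and \eqref{pos} says that \(d(Z,q)=d(Z,q')\). The momentum, together with \((\hat x,\hat v)\) in the case of the binary, determines the state of the particle up to translation along this geodesic. The distance from \(Z\) fixes the translation.

Consider first the equations for \(K^\pm\). For a particle moving to the right, multiply the equation for \(K^-\) by \(e^{\alpha}\) and the equation for \(K^+\) by \(e^{-\alpha'}\). In each of them one side becomes \(O(e^{-cD_j})\). Treating the other direction symmetrically, we obtain
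\begin{equation}\label{trans}
P_2+|P_1|\sinh\beta=\err\quad\text{on departure},\qquad P_2-|P_1|\sinh\beta=\err\quad\text{on arrival}.
\end{equation}
Here \(P\) is the outgoing or incoming momentum of the particle at the event, computed from the flat limits. Particles which meet share the same \(\beta\), and their total \(P_2\) is conserved. Subtract their arrival equations from their departure equations, and do the same for each particle which meets no other. This gives \(\beta=\err\), and then \(P_2=\err\) in every case. So \eqref{trans} is equivalent to setting all the transverse unknowns, including \(\im v^\pm\), equal to error terms.

At the initial event, which we take to be an encounter, there are no arrival equations. We impose them by hand, with zero error, for the binary and the messenger. For body 4 we impose instead
\begin{equation}\label{one}
K^+_1+K^+_2+K^+_3+K^+_4=1
\end{equation}
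in the original units. After multiplication by \(e^{-\alpha}\varepsilon_0^{1/2}\), where \(\alpha\) is the coordinate of body 4, this has the form of its arrival equation.

Substitute the transverse unknowns into the remaining equations. Up to error terms, these say that the particles follow the model from each event to the next, that the spectators keep their state, and that the polar angle advances at the Keplerian rate. Adding the polar angle equations over a round shows that \(\Theta\) has its model value, up to an error term.

Let \(\mathbf x_k\) be the deviation from the model of the positions \(\alpha\), longitudinal velocities, elements and spectators just before the \(k\)th encounter. By Proposition~\ref{model}(iv), the value of \(\Theta\) determines \(\phi\) as a smooth function of \(\mathbf x_k\). The model then determines every other unknown of the round, and \(\mathbf x_{k+1}\). Let \(\mathbf y_k\) be the deviations of those other unknowns, including \(\phi\), from the values so determined. The system now has the form \eqref{normal}.

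Lemma~\ref{shadow} provides a solution, and the half-flights join up into one regularised motion. Its total duration is \(O(\sum D_j\varepsilon_j^{1/2})<\infty\). Between events the paths of the particles have small total geodesic curvature, so they stay near their chords, and hence near the axis.

\subsection{Excluding collisions}

The only collisions which can occur are at the bounces. Condition \eqref{one} was imposed to remove them.

\begin{lem}\label{nocoll}
Only finitely many of the bounces are collisions.
\end{lem}
\begin{proof}
Use half-plane coordinates \((X,Y)\) in which the Killing field of \(K^+\) is \(\partial_X\). Its length is \(1/Y=e^\alpha\cosh\beta\). Write \(K_i=K_i^+\). Then, exactly,
\begin{equation}\label{linear}
\dot X_i=\frac{Y_i^2K_i}{m_i},\qquad \dot K_i=\sum_{l\ne i}\frac{m_im_l(X_l-X_i)}{Y_iY_l\sinh^3d_{il}} .
\end{equation}
The spectators change \(K_1+\dots+K_4\) by \(O(\varepsilon_j^{1/2})\) in each flight. By \eqref{one}, this sum tends to a limit close to 1. Since \(\varepsilon_j^{-1}\) grows like a power of \(D_j\), and the binary has \(\alpha\le-cD_j\), both \(K_1\) and \(K_2\) tend to zero. So does \(K_3\) at the encounters, and so does the total effect of the binary on \(K_3\) and \(K_4\) during a round.

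Suppose that infinitely many bounces are collisions, and consider a late one. Move it to \(t=0\) and \((X,Y)=(0,1)\) by a translation and a dilation, and pass to local units. This multiplies all the \(K_i\) by a common factor. Let \(k\) be the value of \(K_3+K_4\) at the collision, let \(\chi\) be the angle between the line of collision and the vertical, and put \(B=|k|+|\chi|\). Then \(k\ne0\) and \(B\to0\). Throughout the round \(K_3+K_4=k+o(k)\), and at both of its ends \(K_3=o(k)\).

Fix a large \(L\). If the collision had Fermi coordinate \(\alpha\), then \(|k|\asymp\varepsilon_j^{1/2}e^{-\alpha}\). For \(|t|\le L\) the outside forces are \(O(e^{-2\alpha})=o(k)\). Without them, the regularised motion of the pair is a smooth \(O(\varepsilon_j)\) perturbation of the flat one, and is symmetric under \(X\mapsto-X\). Its horizontal components are thus odd in \((k,\chi)\), and agree with those of the flat collision orbit up to \(o(B)\). Hence
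\begin{equation}\label{ends}
K_3(\pm L)=\frac{m_3k}{m_3+m_4}\pm c_L\chi+o(B),\qquad |X_3-X_4|\le CLB\quad\text{at }t=\pm L,
\end{equation}
where \(c_L\) is bounded above and below independently of \(L\).

In the rest of the round, the unscaled distance \(d=d_{34}\) is comparable to \(\varepsilon_j|t|\). Moreover \(c\le Y_3\le Ce^{1.1d}\) and \(|\log Y_4|\le0.1d+C\). As long as \(K_3=O(B)\), equations \eqref{linear} give \(|X_3-X_4|\le CB|t|e^{2.2d}\). The contribution of body 4 to \(\dot K_3\) is then at most
\[
CB\varepsilon_j^3|t|e^{2.3d}/\sinh^3d\le CB/t^2 .
\]
So \(K_3\) changes by \(O(B/L)+o(B)\) between \(t=\pm L\) and the ends of the round. By \eqref{ends}, both \(k\) and \(\chi\) are \(O(B/L)+o(B)\). For large \(L\) this is a contradiction.
\end{proof}

We start the motion after its last collision. Together with Proposition~\ref{few}, this proves the following.

\begin{thm}\label{hyp}
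Let \(n\ge2\). For \(N\le3\) the \(N\)-body problem in \(H^n\) has no non-collision singularities. For every \(N\ge4\) it has one, whenever \((m_1,\dots,m_4)\) belongs to a certain non-empty open set, the other masses being arbitrary. In this solution no two bodies ever collide, and bodies \(1\), \(2\) and \(4\) reach the ideal boundary in finite time.
\end{thm}

\section{The sphere}

\subsection{Cycles of encounters}

From now on \(N=3\) and \(J=0\). We measure the eccentricity vector from the direction of \(\sigma y\), which on the sphere points from the binary towards the third body. Let \(\mathcal N_\sigma\) be the 3-manifold of encounters of \(F_\sigma\) with zero energy and zero angular momentum, modulo time translation, rotation and scaling. The shapes \(s^\pm\) and the ratio \(\lambda=a^+/a^-\) are analytic functions on it. We call an encounter \emph{regular} if \((s^-,\lambda)\) are local coordinates there.

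A \emph{cycle} is a periodic sequence of encounters \(\Gamma_k\), alternately in \(\mathcal N_+\) and \(\mathcal N_-\), in which the outgoing binary of each has the same bodies and the same shape as the incoming binary of the next. Its \emph{multiplier} \(\Lambda\) is the product of the ratios \(\lambda_k\) over one period.

\begin{propn}\label{glue}
Suppose that there is a cycle of clean regular encounters with \(\Lambda<1\). Then for every \(h\in\R\) there is a non-collision singularity on \(S^2\) with \(H=h\) and \(J=0\).
\end{propn}
\begin{proof}
Scale \(\Gamma_k\) to have \(a^-=1\), and put \(\varepsilon_{k+1}=\lambda_k\varepsilon_k\) with \(\varepsilon_0\) small. Take a local cross-section of \(\Gamma_k\) among the flat states of zero angular momentum, modulo rotation. By regularity it has coordinates \((s_k^-,a_k^-,a_k^+,E_k)\), where \(E_k\) is the energy. These are our unknowns.

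Insert such a state at a point \(Z\) at scale \(\varepsilon_k\). The component of \(J\) along \(Z\) vanishes. We remove the other two by adding a common velocity \(O(\varepsilon_k^{3/2})\). The condition \(H=h\) then takes the form \(E_k=\err\).

Run the state forwards and backwards until the third body is at distance \(\pi/2\) from \(Q\). By Lemma~\ref{leave} and continuity in time, for \(|t|\ge\varepsilon_k^{-1/2}\) in local units both \(Q\) and \(\sigma q_3\) have covariant acceleration \(O(t^{-2})\). Up to a relative error \(O(\varepsilon_k^{1/2})\), they run in opposite senses along the great circle through \(Z\) in the direction of \(v^\pm\). They reach distance \(\pi/2\) transversally, after a time \(\pi(1+\err)/(2\varepsilon_k|v^\pm|)\). In the frame \((q_3,Q\times q_3)\) the elements are then \(a_k^\pm+\err\) and \(s_k^\pm+\err\). As \(\nu|v^\pm|^2=m_1m_2/a_k^\pm+2E_k\), the polar angle has turned through
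\begin{equation}\label{angle}
\frac\pi2\sqrt{\frac\nu\mu}\ \frac{1+O(E_k)+\err}{\varepsilon_ka_k^\pm}.
\end{equation}

Compare the forward end of the \(k\)th piece with the backward end of the next. We claim that if \((\hat x,\hat v)\) agree, then the states agree up to rotation. The positions can certainly be made to coincide. Given the positions, the velocities with prescribed \(\hat v\) and \(J=0\) form an affine line. Its direction is within \(O(\varepsilon_k)\) of that in which \(Q\) and \(q_3\) separate along their great circle. The kinetic energy is quadratic on this line, and both states lie on the same side of its minimum. As both have energy \(h\), they coincide.

We therefore equate the elements. We also equate the polar angles, up to the multiple of \(2\pi\) nearest to their difference when the unknowns take the values of the cycle. After substituting \(E_k=\err\), the equations for \(a\) and for the angle become
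\[
\frac{\lambda_k}{a_k^+}-\frac1{a_{k+1}^-}=\err,\qquad \frac{\lambda_k}{a_k^+}+\frac1{a_{k+1}^-}=2+\err,
\]
by \eqref{angle}. Thus \(a_k^+=\lambda_k+\err\) and \(a_{k+1}^-=1+\err\), and we set \(a_0^-=1\). What remains is \(s^-_{k+1}=s_k^++\err\), so the system has the form \eqref{normal}.

By Lemma~\ref{shadow} the pieces can be rotated to fit together. The resulting solution has no collisions or antipodal pairs, and lasts for a time \(O(\sum\varepsilon_k^{1/2})<\infty\). Its largest mutual distance comes arbitrarily close to both \(0\) and \(\pi\) as the end approaches, so the positions have no limit.
\end{proof}

The rest of this section constructs such a cycle. We first find a collinear one, and then bifurcate from it.

\subsection{Transverse variations}

A collinear encounter \(\Gamma\in\mathcal N_\sigma\) has \(g^\pm=0\) and \(e^\pm\in\{1,-1\}\). Nearby shapes have coordinates \((\omega,g)\), where \(\omega\) is the angle through which \(e\) has turned. Let \(T(\Gamma)\) be the space of solutions of the variational equation which are perpendicular to the line and have zero angular momentum, modulo rotation. This is a symplectic plane. Define
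\[
\xi^\pm=\big(\mu\sqrt{ma^\pm}\big)^{1/2}(d\omega^\pm,dg^\pm)\colon T(\Gamma)\longrightarrow\R^2 .
\]
These maps preserve area. To see this, rotate at a large time so that \(y\) is real. The symplectic form is then that of the Kepler problem for \(x\), in which \(\omega\) is conjugate to the angular momentum \(\mu\sqrt{ma}\,g\). Now pass to the limit using Lemma~\ref{limits}.

In particular \(s^-\), together with any extension of a parameter along the curve of collinear encounters, gives coordinates on \(\mathcal N_\sigma\). So \(\Gamma\) is regular exactly when \(\lambda\) has non-zero derivative along that curve. We put
\[
B(\Gamma)=\xi^+(\xi^-)^{-1}\in SL(2;\R).
\]
Time reversal replaces \(\lambda\) by \(1/\lambda\), and \(B\) by \(SB^{-1}S\), where \(S=\operatorname{diag}(1,-1)\).

At each binary collision of \(\Gamma\), the variation of the angular momentum of the colliding pair is a linear form on \(T(\Gamma)\). It is non-zero, because rotation and the vanishing of the total angular momentum can be used to eliminate the variations of \(y\) and \(\dot y\), leaving the regularised variables of the pair free. We call these forms, together with \(dg^\pm\), the \emph{collision forms}. There are countably many, and they accumulate only at non-zero multiples of \(dg^\pm\).

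\begin{lem}\label{clean}
Suppose that no collision form vanishes on \(\zeta\in T(\Gamma)\). Let non-collinear encounters converge to \(\Gamma\) in \(\mathcal N_\sigma\), with the direction of \((\omega^-,g^-)\) converging to that of \(\pm\xi^-(\zeta)\). Then all but finitely many of them are clean.
\end{lem}
\begin{proof}
A collision can only occur near a collision of \(\Gamma\), in regularised time, and only if the angular momentum of the pair vanishes there. Divided by \(|(\omega^-,g^-)|\), that angular momentum converges in absolute value to a fixed positive multiple of its variation along \(\zeta\). By Lemma~\ref{limits} the convergence is uniform along the two tails.
\end{proof}

\subsection{The antipodal encounter}

Consider collinear solutions of \(F_-\) with zero energy, labelled so that \(q_2\le q_1<q_3\). The energy relation gives \(r_{13}\ge(m_3/m_2)x\), so \(r_{13}\asymp y\) and \(\ddot y\asymp y^{-2}\). Hence \(\dot y\) is bounded, vanishes exactly once, and has non-zero limits. The energy of the binary stays between two negative constants. Every such solution is therefore an encounter.

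At the moment when \(\dot y=0\), normalise \(a=1\) and write \((u,w)=\sqrt2(\cos\ell,\sin\ell)\). The energy relation determines \(y\) uniquely and analytically. We obtain functions \(\lambda(\ell)\) and \(B(\ell)\) which are analytic in \(\ell\in\R\) and in \emph{all} positive masses. This allows us to carry information from a light third body to general masses.

\begin{lem}\label{anti}
For masses outside a closed set of measure zero, and for every labelling, \(\lambda(\ell)\) is not constant and the matrices \(B(\ell)\) span a space of dimension at least three.
\end{lem}
\begin{proof}
Each property is implied by the non-vanishing of an analytic function of the masses, namely a difference or a Gram determinant. It is enough to check them for the masses of Lemma~\ref{light}, with \(\delta\) small. Take \(a=1\) and \(\tilde x=x_0\in(0,2)\), so that \(\dot{\tilde x}\ne0\). Zero energy gives \(|W^\pm|\to\frac12\). Then \(\lambda=1-4\delta\dot{\tilde x}+o(\delta)\), which takes values on both sides of 1.

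For a transverse variation, rotate so that \(\tilde x\) stays real, and let \(\chi^\pm\) be the variations of \(\arg W^\pm\). These are coordinates on \(T(\Gamma)\), and zero angular momentum makes the variation of \(\dot{\tilde x}\) equal to \(O(\delta^3)\). By Lemma~\ref{light},
\[
d\omega^\pm=-\chi^\pm+o(1),\qquad dg^\pm/\delta=\mp x_0\chi^\pm+o(1).
\]
In the coordinates \((\omega,g/\delta)\), the graph of \(B\) thus tends to the product of the lines through \((1,-x_0)\) and \((1,x_0)\). It follows that, up to a scalar factor, \(B\) tends to the matrix with this kernel and this image,
\[
\begin{pmatrix}x_0&1\\x_0^2&x_0\end{pmatrix}.
\]
Three distinct values of \(x_0\) give independent matrices.
\end{proof}

\subsection{Passing close to triple collision}

We turn to the collinear problem \(F_+\) at zero energy. In this subsection the bodies are labelled in their order on the line. Use polar coordinates \((r,\psi)\) for the mass metric, where \(0\le\psi\le\psi_0<\pi/2\) and the end values are the binary collisions. The potential is \(-U(\psi)/r\), and the only critical point of \(U\) is its minimum, Euler's configuration. With \(V=r^{1/2}\dot r\) and \(dt=r^{3/2}d\tau\),
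\begin{equation}\label{mcg}
r_\tau=Vr,\qquad V^2+\psi_\tau^2=2U,\qquad V_\tau=\tfrac12\psi_\tau^2,\qquad \psi_{\tau\tau}=U'-\tfrac12V\psi_\tau .
\end{equation}
We use the following facts from \cite{Mc}. After regularisation, the last three equations define a flow on a surface. The function \(V\) is proper on it, and increases strictly along non-constant orbits. There are two rest points \(E_\pm\), both hyperbolic saddles, at \(V=\pm V_0\) with \(V_0^2=2\min U\). So every orbit either tends to a rest point or has \(V\to\infty\).

An orbit with \(V\to\infty\) escapes. Indeed, one pair then has \(|x|/r=O(V^{-2})\) and \(|x\dot x|=O(|x|^{1/2})\). The identity \(r\dot r=\mu x\dot x+\nu y\dot y\) shows that \(|y|\) increases and that \(\dot y^2|y|\to\infty\). Since \(\ddot y=O(y^{-2})\), the velocity \(\dot y\) has a non-zero limit, and so the energy of the binary has a negative one. In the same way, both stable branches of \(E_-\) escape backwards, as they have \(V<-V_0\).

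\begin{lem}\label{branch}
For masses outside a closed set of measure zero, the unstable branch of \(E_-\) on which \(\psi\) initially increases escapes.
\end{lem}
\begin{proof}
Otherwise it tends to \(E_+\). Let \(\mathcal Z\) be the closed set of masses for which it does. For masses near a point of \(\mathcal Z\), the branch either lies in the local stable manifold of \(E_+\), or passes it and reaches \(V>V_0\). So \(\mathcal Z\) is locally the zero set of an analytic function. It either has measure zero or contains all masses.

In the second case the number of collisions on the branch would be locally constant, and hence constant. Let the outer masses be 1 and let the middle one tend to zero. Then \(r_{13}\asymp r\) and \(\psi_0\to0\), and
\[
c\le U\le C/\psi+C/(\psi_0-\psi).
\]
By \eqref{mcg}, a maximum of \(\psi\) can only lie below Euler's value, and a minimum only above it. So \(\psi\) turns at most once between collisions, and there \(V\) increases by at most \(\int_0^{\psi_0}\sqrt{2U}\,d\psi\). This tends to zero, while \(V\) has to increase by \(2V_0\ge c\). The number of collisions is therefore unbounded.
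\end{proof}

Fix a stable branch of \(E_-\) and this unstable branch, and place a small cross-section on each near \(E_-\). We use the standard description of the passage by a saddle \cite[Chapter 2]{SSTC}. For every large \(\tau\) there is a unique orbit which goes from one section to the other in time \(\tau\) while staying near \(E_-\). It depends analytically on \(\tau\), and its two ends converge to the two branches. At time \(\tau'\) its distance from \(E_-\) is \(O(e^{-c\tau'}+e^{-c(\tau-\tau')})\). By Lemma~\ref{limits} it is an encounter, which we call \(\Gamma(\tau)\). Below, \(e^{i\tau}\) denotes a rotation of \(\R^2=\C\).

\begin{lem}\label{spiral}
Suppose that \(m_2\le m_1,m_3\). After multiplying the parameter \(\tau\) by a positive constant, there are constants \(b,c_0>0\) and invertible matrices \(C_\pm\) such that, as \(\tau\to\infty\),
\[
\lambda(\Gamma(\tau))=c_0e^{-b\tau}(1+o(1)),\qquad B(\Gamma(\tau))=C_+e^{i\tau}C_-+o(1).
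\]
\end{lem}
\begin{proof}
The first formula follows by integrating \(r_\tau=Vr\). For the second, recall that at zero angular momentum the planar problem reduces to the metric \(dr^2+r^2(d\zeta^2+\cos^2\!2\zeta\,d\psi^2)\), with the collinear configurations at \(\zeta=0\). A transverse variation satisfies \(\zeta_{\tau\tau}+\frac12V\zeta_\tau=(U_{\zeta\zeta}-4\psi_\tau^2)\zeta\). In terms of \(\Xi=r^{1/4}(\zeta,\zeta_\tau)\) this reads
\[
\Xi_\tau=\begin{pmatrix}V/4&1\\U_{\zeta\zeta}-4\psi_\tau^2&-V/4\end{pmatrix}\Xi .
\]
At \(E_-\) this matrix, say \(A\), has square \((U/8+U_{\zeta\zeta})\) times the identity. We claim that \(U_{\zeta\zeta}<-U\) there.

Consider the operator \((\mathcal L\eta)_i=\sum_jm_j(\eta_i-\eta_j)/r_{ij}^3\) on \(\R^3\). It kills translations, and has Euler's configuration as an eigenvector, with eigenvalue \(l>0\) say. Let \(l'\) be its third eigenvalue. Expanding \(U\) along the great circle perpendicular to the collinear configurations gives \(U_{\zeta\zeta}/U=1-l'/l\). Scale so that \(r_{12}=p\), \(r_{23}=q\) and \(p+q=1\). The eigenvector equations for the three differences are
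\[
l=m_1+m_3+m_2(p^{-2}+q^{-2}),\qquad \frac{m_1+m_2}{p^3}=l+m_3\frac{1+q}{q^2},\qquad \frac{m_2+m_3}{q^3}=l+m_1\frac{1+p}{p^2}.
\]
As \(l+l'=\sum_{i<j}(m_i+m_j)/r_{ij}^3\), we find
\[
l'-l=m_1(1+p^{-1}+p^{-2})+m_3(1+q^{-1}+q^{-2})>l ,
\]
where the inequality uses \(m_2\le m_1,m_3\). This proves the claim.

Thus \(e^{\tau A}\) is conjugate to a uniform rotation. Along the passage, the coefficient matrix differs from \(A\) by \(O(e^{-c\tau'}+e^{-c(\tau-\tau')})\). By variation of constants, the transition matrix between the sections is \(C'e^{\tau A}C''+o(1)\), with \(C'\) and \(C''\) invertible. Both \(\Xi\) and \(\xi^\pm\) scale as the fourth root of length. The matrices relating them at the two sections therefore converge to those of the two branches.
\end{proof}

\subsection{Closing the cycle}

Fix masses outside the exceptional sets of Lemmas~\ref{anti} and~\ref{branch}, for every labelling, and put a lightest body in the middle. We form a collinear cycle from four encounters:
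\begin{enumerate}
\item[--] the passage \(\Gamma(\tau_1)\), which shrinks the binary greatly;
\item[--] an antipodal encounter with parameter \(\ell_1\);
\item[--] the time reversal of \(\Gamma(\tau_2)\), which enlarges the binary again;
\item[--] an antipodal encounter with parameter \(\ell_2\).
\end{enumerate}
The antipodal encounters preserve the binary and its collinear shape, so their labellings can be chosen to make the shapes match. Let \(W\) be the product of the four matrices \(B\), and let \(\gamma=\Lambda^{1/4}\). The variations of \((\omega,g)\) are carried round the cycle by \(\gamma^{-1}W\). We want this matrix to have an eigenvalue \(\pm1\) while \(\gamma<1\).

\subsubsection*{The limiting problem}

Put \(\tau_1=\tau+2\pi k\) and \(\tau_2=\tau_1+\Delta\), and let \(k\to\infty\). By Lemma~\ref{spiral}, \(\gamma\) tends to a constant multiple of \(e^{b\Delta/4}\), and \(C_-WC_-^{-1}\) tends to
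\[
W_\infty=M_2e^{i(\tau+\Delta)}M_1e^{i\tau},\qquad M_1=SC_+^{-1}SB(\ell_1)C_+,\qquad M_2=C_-B(\ell_2)SC_-^{-1}S .
\]
Both \(M_1\) and \(M_2\) have determinant 1. Rotations span a space of dimension two. By Lemma~\ref{anti} and analyticity, we may therefore fix \(\ell_1\) and \(\ell_2\) so that both antipodal encounters are regular and \(M_1\) is not a rotation. Write \(M_jz=\alpha_jz+\beta_j\bar z\), so that \(|\alpha_j|^2-|\beta_j|^2=1\) and \(|\alpha_1\alpha_2|>1\). Then
\[
\tr W_\infty=2\re\big(\alpha_1\alpha_2e^{i(2\tau+\Delta)}\big)+2\re\big(\bar\beta_1\beta_2e^{-i\Delta}\big).
\]
Choose an interval of \(\Delta\) on which the limiting \(\gamma\) satisfies \(\gamma<1\) and \(\gamma+1/\gamma<2|\alpha_1\alpha_2|\). Shrink it so that \(\varsigma\re(\bar\beta_1\beta_2e^{-i\Delta})\ge0\) for a fixed sign \(\varsigma\). Since \(|\beta_1\beta_2|<|\alpha_1\alpha_2|\), the equation
\[
\tr W_\infty=\varsigma(\gamma+1/\gamma)
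\]
has a simple root \(\tau(\Delta)\), analytic in \(\Delta\). At this root \(\varsigma\gamma\) is a simple eigenvalue. Its eigenvector gives vectors \(z_1,z_2\) with
\begin{equation}\label{eig}
z_2=e^{i(\tau+\Delta)}M_1z_1,\qquad \varsigma\gamma z_1=e^{i\tau}M_2z_2 .
\end{equation}

Neither \(z_1\) nor \(z_2\) has a direction independent of \(\Delta\). Suppose that \(z_1\) does, and normalise it to be constant. Let \(\varphi=\arg z_2\). By \eqref{eig}, up to additive constants,
\[
\tau+\Delta=\varphi,\qquad \tau=-\arg M_2e^{i\varphi},\qquad b\Delta/4=\log|M_2e^{i\varphi}| .
\]
So \(\varphi\) is not constant, and the analytic function
\[
\varphi+\arg M_2e^{i\varphi}-(4/b)\log|M_2e^{i\varphi}|
\]
is constant on an interval. This is impossible, because it increases by \(4\pi\) when \(\varphi\) increases by \(2\pi\). The argument for \(z_2\) is the same, with \(M_1\) in place of \(M_2\) and the opposite sign before the logarithm.

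As \(k\to\infty\), the part of the cycle between two visits to a saddle converges to a fixed chain: a branch, an antipodal encounter, and the reversed branch. The transverse variation along this chain is determined by \(z_1\) or \(z_2\) through linear isomorphisms. Each of its countably many collision forms thus excludes one direction of \(z_j\), and hence countably many \(\Delta\). Fix a value \(\Delta_0\) which is not excluded.

\subsubsection*{A collinear cycle}

For finite \(k\) consider the analytic function
\[
G(\tau_1,\tau_2)=\tr W-\varsigma(\gamma+1/\gamma).
\]
Let \(k\) be large and let \(\Delta\) be near \(\Delta_0\). On the line \(\tau_2-\tau_1=\Delta\), the function \(G\) has a zero near \(\tau_1=\tau(\Delta)+2\pi k\) at which it changes sign. No collision form vanishes on the corresponding eigenvector. Indeed, there are no collisions near the saddles, and elsewhere the forms converge uniformly to those of the chains, by Lemma~\ref{limits}.

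We can also arrange regularity. The analytic function \(\lambda(\Gamma(\tau))\) has countably many critical points. If one of \(\tau_1,\tau_2\) is fixed and the other tends to infinity, then \(W\) stays bounded and \(\gamma+1/\gamma\to\infty\). So \(G\) has countably many zeros on each such line. Only countably many \(\Delta\) therefore admit a zero at which \(\tau_1\) or \(\tau_2\) is critical. We avoid these. The result is a regular collinear cycle with \(\Lambda<1\), at \(\tau_1=\tau_*\) say.

\subsubsection*{Leaving the line}

Near each of the four encounters, use \(s^-\) and an extension of the collinear parameter as coordinates. Hold these parameters at \(\tau_1,\ell_1,\tau_1+\Delta,\ell_2\). Composing the four maps \(s^-\mapsto s^+\) gives a map \(P_{\tau_1}\) of the \((\omega,g)\)-plane. It fixes the origin, and has derivative \(\gamma^{-1}W\) there. The determinant
\[
\det(\gamma^{-1}W-\varsigma)=-\varsigma G/\gamma
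\]
has an isolated zero at \(\tau_*\), where it changes sign. The local degree of \(P_{\tau_1}-\varsigma\) at the origin therefore jumps. By Krasnosel'skii's bifurcation argument \cite{Kr}, the equation \(P_{\tau_1}(s)=\varsigma s\) has solutions with \(s\ne0\) arbitrarily close to \((\tau_*,0)\). Their directions converge to the eigenline of \(W\) for the eigenvalue \(\varsigma\gamma\).

By Lemma~\ref{clean}, the four encounters of such a solution are clean when \(s\) is small. They are still regular, and the product of their ratios is still less than 1. If \(\varsigma=1\) they form a cycle. If \(\varsigma=-1\) we follow them by their mirror images, since reflection acts by \((\omega,g)\mapsto(-\omega,-g)\). Proposition~\ref{glue} now applies, and with Proposition~\ref{few} we have the following.

\begin{thm}\label{sph}
Let \(n\ge2\). The 2-body problem on \(S^n\) has no non-collision singularities. For all masses \((m_1,m_2,m_3)\) outside a closed subset of \((0,\infty)^3\) of Lebesgue measure zero, and for every \(h\in\R\), the 3-body problem on \(S^n\) has a non-collision singularity with energy \(h\) and zero momentum. No two bodies are ever coincident or antipodal. As the singular time approaches, the largest mutual distance has lower limit \(0\) and upper limit \(\pi\).
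\end{thm}

\section*{Concluding comments and open questions}

The least number of bodies needed for a non-collision singularity is thus three in positive curvature and four in negative curvature. By \cite{Pa,Xue} it is also four in flat space. Diacu is of course right that no motion on the sphere can become unbounded. What fails there is the flat theorem that a bounded singular motion must end in a collision.

We have not decided whether the exceptional set in Theorem~\ref{sph} is needed. Our proof does not identify it explicitly, and in particular it says nothing about any one prescribed triple of masses. The set enters only through Lemmas~\ref{anti} and~\ref{branch}. These are statements about flat collinear problems, and could be checked for given masses by validated computation.

Theorem~\ref{hyp} is sharp in the number of bodies, but it uses a light messenger. The cycle of Section 4 does not transfer, since it enlarges the binary at one stage, and a messenger which has been slowed down cannot catch up with its partners. It would be very interesting to know whether four bodies of arbitrary masses can escape in finite time, in either hyperbolic or flat space.

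\begin{thebibliography}{BGMM}
\small
\bibitem[Ar]{Ar} P. Arathoon, Singular reduction of the 2-body problem on the 3-sphere and the 4-dimensional spinning top, arXiv:1904.00801.
\bibitem[AB]{AB} A. Arsie and N. A. Balabanova, Collision trajectories and regularisation of two-body problem on \(S^2\), \emph{J. Geom. Phys.} 191 (2023), 104883.
\bibitem[Bo]{Bo} S. Bolotin, Chaotic dynamics for the two-body problem on a sphere, \emph{Chaos} 35 (2025), 083134.
\bibitem[BM]{BM} S. V. Bolotin and R. S. MacKay, Periodic and chaotic trajectories of the second species for the \(n\)-centre problem, \emph{Celestial Mech. Dynam. Astronom.} 77 (2000), 49--75.
\bibitem[BGMM]{BGMM} A. V. Borisov, L. C. Garc\'ia-Naranjo, I. S. Mamaev and J. Montaldi, Reduction and relative equilibria for the two-body problem on spaces of constant curvature, \emph{Celestial Mech. Dynam. Astronom.} 130 (2018), 43.
\bibitem[Di]{Di} F. Diacu, On the singularities of the curved \(n\)-body problem, \emph{Trans. Amer. Math. Soc.} 363 (2011), 2249--2264.
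\bibitem[DPS]{DPS} F. Diacu, E. P\'erez-Chavela and M. Santoprete, The \(n\)-body problem in spaces of constant curvature, arXiv:0807.1747.
\bibitem[Ge]{Ge} J. L. Gerver, The existence of pseudocollisions in the plane, \emph{J. Differential Equations} 89 (1991), 1--68.
\bibitem[GHX]{GHX} J. Gerver, G. Huang and J. Xue, A new mechanism for noncollision singularities, arXiv:2202.08534.
\bibitem[Kr]{Kr} M. A. Krasnosel'skii, \emph{Topological Methods in the Theory of Nonlinear Integral Equations}, Pergamon, 1964.
\bibitem[MM]{MM} J. N. Mather and R. McGehee, Solutions of the collinear four body problem which become unbounded in finite time, \emph{Lecture Notes in Physics} 38 (1975), 573--597.
\bibitem[Mc]{Mc} R. McGehee, Triple collision in the collinear three-body problem, \emph{Invent. Math.} 27 (1974), 191--227.
\bibitem[Mo]{Mo} R. Moeckel, Chaotic dynamics near triple collision, \emph{Arch. Rational Mech. Anal.} 107 (1989), 37--69.
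\bibitem[Pa]{Pa} P. Painlev\'e, \emph{Le\c cons sur la th\'eorie analytique des \'equations diff\'erentielles}, Hermann, 1897.
\bibitem[Sh]{Sh} A. V. Shchepetilov, Nonintegrability of the two-body problem in constant curvature spaces, \emph{J. Phys. A} 39 (2006), 5787--5806.
\bibitem[SSTC]{SSTC} L. P. Shilnikov, A. L. Shilnikov, D. V. Turaev and L. O. Chua, \emph{Methods of Qualitative Theory in Nonlinear Dynamics, Part I}, World Scientific, 1998.
\bibitem[Xia]{Xia} Z. Xia, The existence of noncollision singularities in Newtonian systems, \emph{Ann. of Math.} 135 (1992), 411--468.
\bibitem[Xue]{Xue} J. Xue, Non-collision singularities in a planar 4-body problem, \emph{Acta Math.} 224 (2020), 253--388.
\end{thebibliography}
\end{document}
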